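# Sampling a polytope with Õ(√n) factorizations, and its volume in subcubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^n$ be a polytope given by $m$ inequalities. We sample almost uniformly from $K$, from a cold start, at the cost of $\tilde O(\sqrt n)$ matrix factorizations. This matches the iteration count of the Lee–Sidford interior-point method for linear programming. We estimate the volume of $K$ in time $\tilde O(mn^2/\varepsilon^2)$, and also in time $\tilde O(m^{2.88}/\varepsilon^2)$. For $m=O(n)$, the previous bounds were about $n^{3.37}$ for sampling and $n^{4.04}$ for volume. We carry the multiscale representation that Dong, Lee and Ye introduced for the central path over to Hamiltonian Monte Carlo. A random rounding of the slacks makes the representation change sparsely, while preserving the target distribution and the spectral gap.

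## 1. Introduction

Let $K=\{x\in\mathbb R^n:Ax<\mathbf 1\}$ be bounded, where $A\in\mathbb R^{m\times n}$ has no zero row. Write $s=s(x)=\mathbf 1-Ax$ for the slack vector. We are given $R\ge2$ such that $s_i\le R$ on $K$ for all $i$. A polytope lying between known concentric balls of radii $r<r'$ takes this form after translation and row scaling, with $R=1+r'/r$. We assume neither a warm start nor that $K$ is well rounded.

We work in the real RAM model, with unit-cost scalar operations (including square root, exp, log and floor) and unit-cost uniform and Gaussian draws. The notation $\tilde O$ hides powers of $\log(mR/\varepsilon)$, where $0<\varepsilon<1/2$. We fix an admissible matrix multiplication exponent $2<\omega\le2.372$.

Join two variables if they occur in a common inequality. We may be given a tree decomposition of this graph with $O(n)$ bags of size at most $\tau$. **The choice $\tau=n$ is always available**, so the results apply to every polytope.

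**Theorem 1.** A point whose law is within total variation distance $\varepsilon$ of uniform on $K$ can be generated in expected time $\tilde O(m\sqrt n\,\tau^{\omega-1})$. In particular, expected time $\tilde O(mn^{\omega-1/2})$ always suffices.

**Theorem 2.** With probability at least $3/4$, the volume of $K$ can be estimated within a factor $1\pm\varepsilon$ in time $\tilde O(mn\tau/\varepsilon^2)$. In particular, time $\tilde O(mn^2/\varepsilon^2)$ always suffices.

**Theorem 3.** The same volume guarantee can be achieved in time $\tilde O(m^{\omega+1/2}+m^{2.85}/\varepsilon^2)$.

### Previous results

Polynomial-time algorithms for both problems go back to Dyer, Frieze and Kannan [DFK]. The best running times known to us are below, with logarithms and $\varepsilon$ suppressed.

| | Sampling from a cold start | Volume |
|---|---|---|
| Lee–Vempala [LV] | $m^2n^{\omega-1/3}$ | $m^2n^{\omega-1/3}$ |
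| Jia–Laddha–Lee–Vempala [JLLV] | $mn^{3.69}$ | $mn^{3.69}$ |
| Gu–Shi–Tian–Yang [GSTY] | $m^2n^{\omega-1}$ | |
| **This paper** | $mn^{\omega-1/2}$ | $\min(mn^2,\ m^{2.88})$ |

The sampler of [GSTY] uses $\tilde O(m)$ iterations of cost $O(mn^{\omega-1})$ each. Theorem 1 improves on it by a factor $m/\sqrt n$.

Weighted barriers give $\tilde O(m^{1/3}n^{4/3})$ steps of exact Riemannian Hamiltonian Monte Carlo [GKV]. They also give $\tilde O(n^2)$ Dikin steps from a warm start [CK] and $\tilde O(n^{41/16})$ from a cold start [K]. All these counts are at least the square of the $\tilde O(\sqrt n)$ iterations that suffice for linear programming [LS]. Theorem 1 closes this gap.

For general convex bodies, Liu, Peng, Stepin and Tang [LPST] estimate volume with $\tilde O(n^3/\varepsilon^2)$ membership queries. They also report an $\tilde O(n^{5/2})$-query cold-start sampler of Kook and Vempala. Even if each query were amortized to $O(m)$ time, these would give $mn^3$ and $mn^{5/2}$.

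### Approach

Dong, Lee and Ye [DLY] solve linear programs of small treewidth in nearly linear time. As in the robust central path of [CLS], they replace the iterate by an approximation whose coordinates rarely change. Their key idea is to store the true iterate in a multiscale basis derived from a Cholesky factorization. Every coordinate moves at every step, but the stored coefficients change sparsely.

We do the same for a particle moving in the logarithmic barrier. The force is computed from rounded slacks, so the trajectory is piecewise parabolic. When one rounded slack changes, only $\tilde O(\tau)$ multiscale coefficients change.

An optimizer can tolerate a crude approximation of the force, but a sampler must keep the correct distribution. The new step is to make the offsets of the rounding grids auxiliary random variables. By scale invariance of the logarithm, the law of the position is then unchanged. Moreover, the variance of the rounded force is bounded by the Hessian of the barrier, which is exactly the term that Bochner's identity controls.

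We also use several known ideas:

- randomized and exactly solvable Hamiltonian Monte Carlo [BS, PP];
- hypocoercivity [DMS, EL], applied to convex bodies in [LPST];
- checking distant constraints only occasionally [MV];
- annealing [LoV1] along the barrier [LV];
- updating two groups of walkers from one another [FHLG].

## 2. Preliminaries

Put
$$\zeta=c_0(\varepsilon/(mR))^{10},\qquad \ell=\log(1/\zeta),$$
where $c_0$ is a sufficiently small absolute constant. The Poincaré constant $C_P(\pi)$ is the least $C$ such that $\operatorname{Var}_\pi f\le C\,\mathbb E_\pi|\nabla f|^2$ for all $f$. We use four published facts about log-concave probability measures $\pi\propto e^{-U}$ on convex subsets of $\mathbb R^n$.

- **(F1)** [BL] If $\nabla^2U\succ0$, then $\operatorname{Var}_\pi f\le\mathbb E_\pi[\nabla f^\top(\nabla^2U)^{-1}\nabla f]$.
- **(F2)** (Nguyen, Wang; see [FMW].) $\operatorname{Var}_\pi U\le n$.
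- **(F3)** [M] If two log-concave measures are within total variation distance $1/2$, their Poincaré constants agree up to an absolute factor.
- **(F4)** (See [LoV2].) One-dimensional marginals are log-concave. A log-concave density $\varrho$ on $\mathbb R$ with median $b$ satisfies $\varrho(z)|z-b|=O(1)$. If it is supported on $(0,\infty)$, its mass above $tb$ is at most $2^{-t}$ for $t\ge1$.

The last two statements follow from the exponential decay of isotropic log-concave densities and the log-concavity of the tail function. By (F4), we can fix an absolute $c_1>0$ such that a positive log-concave variable with median $b$ is below $c_1b$ with probability at most $1/10$.

### The multiscale basis

The next lemma is a blocked version of the construction in [DLY].

**Lemma 4.** Given a positive diagonal matrix $D\in\mathbb R^{m\times m}$, we can compute in time $\tilde O(m\tau^{\omega-1})$ an invertible matrix $M$, its determinant, and $W=AM$, such that $W^\top DW=I$. Every row of $W$ and of $M$ has $\tilde O(\tau)$ nonzero entries.

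*Proof.* Recursively remove balanced separators of size at most $\tau$, as in [DLY, §4], stopping at pieces with at most $\tau$ variables. In time $\tilde O(n\tau)$ this partitions the columns into blocks of size at most $\tau$. The blocks form a binary tree of depth $\tilde O(1)$ with $\tilde O(n/\tau)$ nodes.

Append the rows of $I_n$ to $A$, with weight zero. The support of a row is a clique, so the blocks it meets lie on one path to the root. Assign the row to the lowest of them. Let $I_v$ be the set of rows assigned to the subtree of $v$. The columns of block $v$ are supported on $I_v$.

Process the nodes from the bottom up. At $v$, orthonormalize its columns in the $D$-inner product, and project them out of the columns of all its ancestors. This changes only rows in $I_v$, so the support property persists. Incomparable blocks have disjoint supports, so the final columns are orthonormal.

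Node $v$ costs $\tilde O((|I_v|+\tau)\tau^{\omega-1})$, and $\sum_v|I_v|=\tilde O(m)$. At the end, the appended rows hold $M$. Its determinant is the product of the determinants of the orthonormalizing maps. ∎

Write $x=My$, and let $w_i$ be row $i$ of $W$. Then
$$s_i=1-w_i\cdot y,\qquad \sum_iD_iw_iw_i^\top=I,\qquad \sum_iD_i|w_i|^2=n. \tag{1}$$

We represent a piece of trajectory as $y(t)=y(0)+p(t)$, where $p$ is a vector of polynomials of degree at most two. Apart from resetting $p$ to zero, we access it through two **row operations**, each costing $\tilde O(\tau)$:

- Push$(i,f)$ adds $f(t)w_i$ to $p(t)$, for a scalar quadratic $f$.
- Read$(i)$ returns the polynomial $s_i(t)=s_i(0)-w_i\cdot p(t)$.

Between trajectories we store only the slack vector. The point is recovered as $x=MW^\top D(\mathbf 1-s)$.

## 3. The mixing procedure

Define on $K$
$$U_{\alpha,\beta}=\sum_{i=1}^m\big(\beta(s_i-1)-\alpha\log s_i\big),\qquad \pi_{\alpha,\beta}\propto e^{-U_{\alpha,\beta}}.$$
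In this section, fix $0\le\beta\le\alpha$ with $\zeta\le\alpha\le\zeta^{-3}$, and drop the subscripts.

Let $b_i$ be the median of $s_i$ under $\pi$. Call $u\in\mathbb R^m$ **adapted** to $\pi$ if
$$c_1b_i\le u_i\le3\ell b_i\quad\text{for all }i.$$

**Proposition 5.** Suppose $u$ is adapted to $\pi$, and we have the basis of Lemma 4 for $D_i=\alpha/u_i^2$. There is a randomized procedure Mix, with transition kernel $Q$, that has the following properties for every input measure $\rho\le3\pi$, of any total mass.

(a) $\|\rho Q-\rho(K)\pi\|_{TV}=O(\zeta)$.

(b) Outside an event of measure $O(\zeta)$, the expected number of row operations is at most a quantity $\mathcal C(\alpha)\ge m$ with
$$\mathcal C(\alpha)=\tilde O\big(m+\sqrt{mn/\alpha}\big).$$
All other work takes $\tilde O(1)$ expected time per row operation.

Here and below, the expectation of $X$ outside an event $\mathcal B$ means $\mathbb E[X\mathbf 1_{\mathcal B^c}]$. We prove the proposition in the coordinates $y$.

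### 3.1 Extending the barrier

Let $\eta=\zeta/(8(2m+n/\alpha))$. Mix first draws independent thresholds $\eta_i$ uniformly from $[\eta,2\eta]$. They are random only to keep nearly identical constraints from acting simultaneously.

In term $i$ of $U$, replace $-\log s_i$ for $s_i<\eta_i$ by its tangent line at $\eta_i$. This gives a convex function $\tilde U$ on all of $\mathbb R^n$ with Lipschitz gradient. Almost everywhere,
$$\nabla^2\tilde U=\sum_{i:\,s_i>\eta_i}\frac{\alpha}{s_i^2}w_iw_i^\top. \tag{2}$$

Since $K$ is bounded, $\tilde U$ grows at least linearly at infinity. Let $\tilde\pi\propto e^{-\tilde U}$. Let $\hat U$ and $\hat\pi$ be the same objects with every threshold equal to $2\eta$.

**Lemma 6.** For every choice of thresholds, $\pi\le2\tilde\pi\le4\hat\pi$, and the three measures are within total variation distance $O(\zeta)$ of one another. Moreover, $C_P(\tilde\pi)=O(\ell^2)$.

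*Proof.* Integration by parts gives
$$n=\mathbb E_{\hat\pi}[y\cdot\nabla\hat U]=\sum_i\mathbb E_{\hat\pi}\Big[(s_i-1)\Big(\beta-\frac{\alpha}{\max(s_i,2\eta)}\Big)\Big].$$
The integrand is always at least $-2\alpha$. It is at least $\alpha/(8\eta)$ when $s_i<2\eta$. Hence
$$\hat\pi\{\min_is_i<2\eta\}\le8\eta(2m+n/\alpha)=\zeta.$$
We have $\hat U\le\tilde U\le U$, where $U=\infty$ off $K$, with equality when $\min_is_i\ge2\eta$. So the three normalizing constants agree within a factor $1-\zeta$. This proves the first two claims.

The convex set $\Omega=\{2\eta<s_i<3\ell b_i\text{ for all }i\}$ has $\tilde\pi$-measure $1-O(\zeta)$, by (F4). On $\Omega$, equations (1) and (2) give $\nabla^2\tilde U\succeq(c_1/(3\ell))^2I$. Apply (F1) to $\tilde\pi$ conditioned on $\Omega$, and then apply (F3). ∎

### 3.2 Randomly rounded slacks

Put $h=\min(1,\alpha^{-1/2})$, so that $\alpha h^2\le1$. Let $\chi$ be the continuous $1$-periodic function with
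$$\chi(z)=hz-h\,\frac{e^{hz}-1}{e^h-1}\qquad(0\le z\le1).$$
It vanishes at $0$ and $1$, and $-2h^2\le\chi''\le0$ in between. Therefore
$$0\le\chi\le h^2/4,\qquad|\chi'|\le h^2.$$

For offsets $\theta\in[0,1)^m$, define
$$U_\theta(y)=\tilde U(y)+\alpha\sum_i\chi\Big(\frac{\log\max(s_i,\eta_i)}h-\theta_i\Big).$$
The function $-\log s+\chi(h^{-1}\log s-\theta_i)$ is the linear interpolant of $-\log s$ on the grid $\{e^{h(j+\theta_i)}:j\in\mathbb Z\}$. So term $i$ of $U_\theta$ is a continuous piecewise linear function of $s_i$. Its **kinks** are $\eta_i$ and the grid points above $\eta_i$. Write $f_i$ for its current slope. The force is $-\nabla U_\theta=\sum_if_iw_i$.

Consider the probability measure
$$\mu(dy,dv,d\theta)\propto e^{-U_\theta(y)-|v|^2/2}\,dy\,dv\,d\theta.$$

**Lemma 7.** Under $\mu$, the law of $y$ is $\tilde\pi$. Given $y$, the offsets are independent, with densities at most $e^{1/4}$. For almost every $y$,
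$$\mathbb E[\nabla U_\theta\mid y]=\nabla\tilde U,\qquad \operatorname{Cov}(\nabla U_\theta\mid y)\preceq\nabla^2\tilde U. \tag{3}$$

*Proof.* By periodicity, $\int_0^1e^{-\alpha\chi(z-\theta_i)}d\theta_i$ does not depend on $z$. This gives the law of $y$. The density factorizes over the offsets, and $0\le\alpha\chi\le1/4$ gives the bound on their densities.

When $s_i<\eta_i$, rounding does not alter the slope of term $i$. When $s_i>\eta_i$, it adds $\alpha\chi'/(hs_i)$. This has conditional mean zero, because $\int_0^1\chi'e^{-\alpha\chi}=0$. Its square is at most $\alpha^2h^2/s_i^2\le\alpha/s_i^2$. Independence and (2) give (3). ∎

**Lemma 8.** Fix $\theta$. For almost every initial state, the equations $\dot y=v$, $\dot v=-\nabla U_\theta(y)$ have a unique solution for all time. In any bounded time interval it crosses kinks finitely often, always transversally. The flow preserves energy and Lebesgue measure, and hence preserves $\mu$.

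*Proof.* Restrict to an energy sublevel set, which is compact. It meets finitely many kink hyperplanes, and on it speed and acceleration are below some constant $C$.

For small $\sigma$, call a state exceptional if it is within $C\sigma$ of two distinct hyperplanes, or within $C\sigma$ of one hyperplane with normal speed at most $C\sigma$. The exceptional states have measure $O(\sigma^2)$, with a constant independent of $\sigma$.

From any other state, the motion for time $\sigma$ is unique and has at most one crossing, which is transversal. The time-$\sigma$ map conserves energy and is injective by time reversal. It preserves volume, because the phase-space vector field is divergence-free on each side of the switching surface and its normal component is continuous across that surface.

It follows that the initial states reaching an exceptional state at one of the times $0,\sigma,2\sigma,\ldots\le T$ have measure $O((T+1)\sigma)$. Let $\sigma\to0$, and then let $T$ and the energy bound grow. Negative times follow by time reversal. ∎

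Define a Markov kernel $P$ as follows. Given $y$, draw $(v,\theta)$ from its conditional law under $\mu$. Follow the flow for an independent time $T\sim\operatorname{Exp}(1)$, and return the position.

### 3.3 The spectral gap

**Lemma 9.** The operator $P$ is self-adjoint and positive semidefinite on $L^2(\tilde\pi)$. Its spectral gap is at least $1/(C_P(\tilde\pi)+3)$.

*Proof.* The flow preserves $\mu$ and has continuous trajectories. It therefore induces a strongly continuous unitary group $S_t=e^{tB}$ on $L^2(\mu)$. Regard functions of $y$ as elements of this space. For such functions,
$$\langle f,Pg\rangle=\int_0^\infty e^{-t}\langle f,S_tg\rangle\,dt.$$
The map $v\mapsto-v$ fixes these functions and conjugates $S_t$ to $S_{-t}$. So $P$ is self-adjoint. If $f$ is real with spectral measure $\nu_f$, then
$$\langle f,Pf\rangle=\int\frac{d\nu_f(\sigma)}{1+\sigma^2}\ge0,\qquad \langle f,(I-P)f\rangle=\int\frac{\sigma^2\,d\nu_f(\sigma)}{1+\sigma^2}.$$
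For $g$ in the domain of $B^2$, Cauchy–Schwarz in the spectral representation gives
$$\langle f,B^2g\rangle^2\le\langle f,(I-P)f\rangle\big(\|Bg\|^2+\|B^2g\|^2\big). \tag{4}$$

Take $g\in C_c^\infty(\mathbb R^n)$. Both $g$ and $v\cdot\nabla g$ are absolutely continuous along trajectories, with derivatives in $L^2(\mu)$. So $g$ lies in the domain of $B^2$, and
$$Bg=v\cdot\nabla g,\qquad B^2g=v^\top(\nabla^2g)v-\nabla U_\theta\cdot\nabla g.$$

Let $Lg=\Delta g-\nabla\tilde U\cdot\nabla g$. Given $y$, the vector $v$ is standard Gaussian and independent of $\theta$. By (3),
$$\mathbb E[B^2g\mid y]=Lg,\qquad\operatorname{Var}(B^2g\mid y)\le2\|\nabla^2g\|_F^2+\nabla g^\top(\nabla^2\tilde U)\nabla g.$$
Integrating by parts twice gives Bochner's identity,
$$\|Lg\|^2=\mathbb E\|\nabla^2g\|_F^2+\mathbb E[\nabla g^\top(\nabla^2\tilde U)\nabla g].$$
Hence $\|B^2g\|^2\le3\|Lg\|^2$. Also,
$$\|Bg\|^2=\mathbb E|\nabla g|^2=-\langle g-\mathbb Eg,Lg\rangle\le\sqrt{C_P}\,\|Bg\|\,\|Lg\|.$$
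So (4) becomes
$$\langle f,Lg\rangle^2\le(C_P+3)\,\langle f,(I-P)f\rangle\,\|Lg\|^2. \tag{5}$$

The functions $Lg$ are dense in the mean-zero subspace of $L^2(\tilde\pi)$. We recall the standard argument (cf. [CFM]). Suppose $f$ is orthogonal to all of them. Then $F=fe^{-\tilde U}$ satisfies $\Delta F=-\operatorname{div}(F\nabla\tilde U)\in H^{-1}_{\rm loc}$, so $f\in H^1_{\rm loc}$. Testing $Lf=0$ against $\phi^2f$, for a cutoff $\phi$, gives
$$\mathbb E[\phi^2|\nabla f|^2]\le4\,\mathbb E[f^2|\nabla\phi|^2].$$
Letting $\phi\to1$ with $\|\nabla\phi\|_\infty\to0$ shows that $f$ is constant.

Finally, for $f$ of mean zero, let $Lg\to f$ in (5). ∎

Mix simulates $O(\ell^3)$ steps of $P$. By Lemma 6, $\rho\le6\tilde\pi$. By Lemmas 6 and 9, that many exact steps bring $\rho$ within $O(\zeta)$ of $\rho(K)\tilde\pi$, and hence of $\rho(K)\pi$.

It remains to simulate the steps. The input to each exact step is dominated by $6\tilde\pi$. So it suffices to simulate one step started from $\tilde\pi$, with failure probability $O(\zeta^2)$ and the cost stated in (b).

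### 3.4 Simulating one step

Let $d_i$ be the distance from $s_i$ to the nearest kink of term $i$. Put $V_i=\ell|w_i|$ and $\delta=\zeta^{C}$, for a large absolute constant $C$.

1. Draw $T$, and draw each $\theta_i$ by rejection sampling. Reset $p$. For each $i$, call Push$(i,\sqrt{D_i}\,g_it+f_it^2/2)$, where the $g_i$ are independent standard Gaussians. By (1), the initial velocity is standard Gaussian.
2. *Inspect* every constraint at time zero, and process later events in time order with a priority queue. To inspect $i$ at time $t$, call Read$(i)$, compute $d_i$, and schedule its next inspection for time $t+\max(d_i,\delta)/(2V_i)$. If $d_i<\delta$, the constraint is *watched* until then. Abort, returning an arbitrary point, if two constraints are ever watched at once.
3. For the watched constraint, find the next crossing time $t_0$ by solving two quadratic equations. If the crossing occurs during the watch and changes $f_i$ by $\Delta$, then at time $t_0$ call Push$(i,\Delta(t-t_0)^2/2)$, call Read$(i)$, and repeat.
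4. At time $T$, read all the slacks.

Suppose the **speed limits** $|\dot s_i|\le V_i$ hold. Then an unwatched constraint cannot reach a kink before its next inspection. So the simulation is exact unless it aborts.

We analyze the exact flow started from $\mu$, averaging also over the thresholds. Its state has the same law at every fixed time.

**Speed limits.** We have $|f_i|\le3\alpha/\eta$ and $|w_i|\le u_i/\sqrt\alpha\le3\ell R/\sqrt\alpha$. Hence $|\nabla U_\theta|\le\Gamma$ for some $\Gamma=\zeta^{-O(1)}$, and $\dot s_i$ changes by at most $|w_i|$ in time $1/\Gamma$.

At each fixed time, $\dot s_i\sim N(0,|w_i|^2)$. Take a union bound over $i$ and over the multiples of $1/\Gamma$. The speed limits fail somewhere on $[0,T+1]$ with probability at most $\zeta^{-O(1)}e^{-(\ell-1)^2/2}\le\zeta^2$.

**Distance to the kinks.** Fix $i\ne j$. Define a *reference law* in which $y\sim\hat\pi$ and $\eta_i,\theta_i,\eta_j,\theta_j$ are uniform, all independently. By Lemmas 6 and 7, the true law of these variables is at most $2e^{1/2}<4$ times the reference law.

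Under the reference law, the kinks of term $i$ lie in $[\eta,\infty)$ and have intensity at most $3/(hz)$ at $z$. Put $r_i=\max(|s_i|,\eta)$. If $\sigma\le\eta$, every $z\ge\eta$ within $\sigma$ of $s_i$ is at least $r_i/2$. Thus, under the reference law,
$$\Pr(d_i\le\sigma\mid y)\le\frac{12\sigma}{hr_i}. \tag{6}$$
Splitting the next integral at $r_i/2$ and $2r_i$ gives
$$\mathbb E\Big[\frac1{\max(d_i,\delta)}\,\Big|\,y\Big]\le\int_\eta^\infty\frac{3\,dz}{hz\max(|s_i-z|,\delta)}=O\Big(\frac{\log(er_i/\delta)}{hr_i}\Big). \tag{7}$$

By Lemma 6, the median of $s_i$ under $\hat\pi$ is at least $c_1b_i$. Put $a=c_1b_i/2\le R$. By (F4), the density of $s_i$ under $\hat\pi$ is $O(1/a)$ on $[-a,a]$. The function $\log(er/\delta)/r$ decreases for $r\ge\delta$. Integrating separately over $|s_i|\le a$ and $|s_i|>a$ gives
$$\mathbb E_{\hat\pi}\frac{\log(er_i/\delta)}{r_i}=O(\ell^2/a)=\tilde O(1/u_i). \tag{8}$$

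**Aborting.** Let $V=\max(1,V_1,\dots,V_m)$. Suppose the speed limits hold and two constraints are watched at time $t\le T$. Then both stay within $2\delta$ of a kink throughout $[t,t+\delta/(2V)]$.

By (6) and conditional independence under the reference law, the probability that some pair is this close at a fixed time is $O(m^2\delta^2/(h\eta)^2)$. Integrating over $[0,T+1]$ bounds the probability of such an abort by
$$O\big(Vm^2\delta/(h\eta)^2\big).$$
This is at most $\zeta^2$ when $C$ is large enough.

**Inspections.** Under the speed limits, $\max(d_i,\delta)$ grows by at most a factor $3/2$ between consecutive inspections of $i$. So the number of these inspections is at most
$$1+3\int_0^T\frac{V_i\,dt}{\max(d_i(t),\delta)}.$$
By (7) and (8), this has expectation $1+\tilde O(|w_i|/(hu_i))$.

**Crossings.** Crossings are transversal, so the number made by constraint $i$ during $(0,T)$ is at most
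$$\liminf_{\sigma\to0}\frac1{2\sigma}\int_0^T|\dot s_i|\,\mathbf 1\{d_i\le\sigma\}\,dt.$$
At each fixed time, $v$ is independent of the other variables. By Fatou's lemma, (6) and (8), the expected number of crossings is $\tilde O(|w_i|/(hu_i))$.

Finally, Cauchy–Schwarz and (1) give
$$\sum_i\frac{|w_i|}{hu_i}\le\sqrt{\frac{mn}{\alpha h^2}}\le m+\sqrt{mn/\alpha}.$$
This completes the proof of Proposition 5. ∎

## 4. A path of Õ(√n) distributions

We move $(\alpha,\beta)$ along three legs. On each leg, a single parameter $\lambda$ decreases.

1. Take $\alpha=\beta=\lambda$, from $\zeta^{-3}$ to $n/m$.
2. Take $\alpha=n/m$ and $\beta=\lambda$, from $n/m$ to $1/(10mR)$. One extra step then sets $\beta=0$.
3. Take $\beta=0$ and $\alpha=\lambda$, from $n/m$ to $1/(m\ell)$.

Put $\nu=\max(1,\min(n,\alpha m))$. Each step multiplies $\lambda$ by $1-1/(20\ell\sqrt\nu)$, shortened if necessary to end the leg exactly.

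Call the resulting distributions $\pi_0,\dots,\pi_q$. Let $U_k$ be their potentials and $Z_k=\int_Ke^{-U_k}dx$. On each leg, $\log\lambda$ falls by $O(\ell)$, so $\sum_k\nu_k^{-1/2}=O(\ell^2)$. Since $\nu_k\le n$ and $\alpha_km\ge\nu_k/\ell$,
$$q=\tilde O(\sqrt n),\qquad\sum_k\mathcal C(\alpha_k)=\sum_k\tilde O\big(m\sqrt{n/\nu_k}\big)=\tilde O(m\sqrt n). \tag{9}$$

**Lemma 10.** If $\pi,\pi'$ are consecutive distributions, in either order, then $\pi\{d\pi/d\pi'>e\}\le2\zeta$. In particular, after removing mass at most $2\zeta$, the measure $\pi$ is dominated by $3\pi'$.

*Proof.* The extra step changes the potential by at most $1/10$ everywhere, so the claim holds there.

Otherwise, let $\Lambda(\lambda)=\log Z$ along the current leg, defined for all $\lambda>0$. Then $\Lambda''=\operatorname{Var}(\partial_\lambda U)$.

Let $\Phi=-\sum_i\log s_i$. We have $\nabla\Phi^\top(\nabla^2\Phi)^{-1}\nabla\Phi\le m$, since the left side is the squared norm of an orthogonal projection of $\mathbf 1$. So (F1) gives $\operatorname{Var}(\alpha\Phi)\le\alpha m$. Together with (F2), this bounds $\lambda^2\Lambda''$ on each leg:

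- on leg 1, it equals $\operatorname{Var}U\le n$;
- on leg 2, it equals $\operatorname{Var}(U-\alpha\Phi)\le4n$;
- on leg 3, it equals $\operatorname{Var}(\lambda\Phi)\le\lambda m$.

Let $\lambda_1,\lambda_2$ be the parameters of $\pi,\pi'$, and let $\lambda$ be the larger. Then $\Lambda''\le5\nu/\lambda^2$ on $[0.9\lambda,1.1\lambda]$. With $\kappa=\ell+1$, this interval contains $\lambda_2+\kappa(\lambda_1-\lambda_2)$. Convexity and Taylor's theorem give
$$\begin{aligned}\log\mathbb E_{\pi'}\Big(\frac{d\pi}{d\pi'}\Big)^\kappa&=\Lambda(\lambda_2+\kappa(\lambda_1-\lambda_2))-\kappa\Lambda(\lambda_1)+(\kappa-1)\Lambda(\lambda_2)\\&\le\frac{\kappa^2(\lambda_1-\lambda_2)^2}{2}\cdot\frac{5\nu}{\lambda^2}\le\frac1{40}.\end{aligned}$$
Thus $\mathbb E_\pi(d\pi/d\pi')^\ell\le2$, and Markov's inequality finishes the proof. ∎

**Lemma 11.** In the basis for $D=\alpha_0I$, the law $\pi_0$ is within total variation distance $O(\zeta)$ of the standard Gaussian. Moreover,
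$$Z_0=(1\pm O(\zeta))\,|\det M|\int e^{-|y|^2/2}dy.$$

*Proof.* Put $z=Wy$. Then $\alpha_0|z|^2=|y|^2$ and $U_0=\alpha_0\sum_i(-z_i-\log(1-z_i))$. Let $r=8(n+\ell)$. For $|y|\le r$,
$$\big|U_0-|y|^2/2\big|\le\alpha_0\sum_i|z_i|^3\le r^3\alpha_0^{-1/2}\le\zeta.$$
For $|y|\ge r$, convexity shows that both $U_0$ and $|y|^2/2$ are at least $r|y|/4$. Finally,
$$\int_{|y|\ge r}e^{-r|y|/4}dy\le e^{-r^2/8}(8/r)^n\,n!\operatorname{vol}(B_2^n)=O(\zeta).\qquad∎$$

At the other end of the path, let $K'=(1-\zeta/n)K$, so that $\operatorname{vol}K'\ge(1-\zeta)\operatorname{vol}K$. All slacks on $K'$ exceed $\zeta/n$. Hence $U_q\le2$ on $K'$, while $U_q\ge-1$ on $K$. The function $Y_q=\mathbf 1_{K'}e^{U_q}$ therefore satisfies
$$0\le Y_q\le e^2,\qquad\mathbb E_{\pi_q}Y_q=\frac{\operatorname{vol}K'}{Z_q}\ge\frac{1-\zeta}e. \tag{10}$$

## 5. Sampling

Mix needs an adapted vector $u$, and its input must remain warm after conditioning on $u$. We arrange both by keeping two groups of $J=\lceil3\ell\rceil$ points. Initially all points are independent draws from the Gaussian of Lemma 11.

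**Phase $k$**, for $k=1,\dots,q$, proceeds as follows.

1. Let $u_i$ be the largest value of $s_i$ in group 2. Compute the basis for $D_i=\alpha_k/u_i^2$. Apply Mix for $\pi_k$ independently to each point of group 1.
2. Repeat with the roles exchanged, using the updated group 1.

If some $u_i\le0$, stop and return an arbitrary answer.

**Lemma 12.** After phase $k$, the joint law of the points is within $O((k+1)J\zeta)$ of $\pi_k^{\otimes2J}$.

Moreover, there is $\xi=O(qJ\zeta)$, with $\xi\ge\zeta$, such that the following holds for each call to Mix in phase $k$. After discarding an event of probability at most $\xi$, the joint law of $u$ and the input point is dominated by $\gamma\otimes3\pi_k$, for a probability measure $\gamma$ on vectors adapted to $\pi_k$.

*Proof.* Let $b_i$ be the medians under $\pi_k$, and consider a point drawn from $\pi_{k-1}$ or $\pi_k$. By Lemma 10 and (F4), for each $i$ it has $s_i<c_1b_i$ with probability at most $1/2$. It has $s_i>3\ell b_i$ for some $i$ with probability $O(\zeta)$. So the coordinatewise maximum over $J$ independent such points is adapted, except with probability $m2^{-J}+O(J\zeta)=O(J\zeta)$.

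Suppose the joint law before phase $k$ is exactly $\pi_{k-1}^{\otimes2J}$. Condition on group 2, with $u$ adapted. The points of group 1 remain independent with law $\pi_{k-1}$. By Lemma 10 and Proposition 5(a), their outputs are within $O(J\zeta)$ of $\pi_k^{\otimes J}$.

The joint law is now within $O(J\zeta)$ of $\pi_k^{\otimes J}\otimes\pi_{k-1}^{\otimes J}$. The same argument applies with the groups exchanged. Total variation errors add over the phases, which proves the first claim.

Under each of these product laws, the input to a call is independent of its vector $u$. Lemma 10 then gives the second claim. ∎

**Proof of Theorem 1.** Run all $q$ phases. Test the $2J$ final points in turn, accepting a point $x$ with probability $Y_q(x)/e^2$. Return the first accepted point, or the origin if none is accepted.

For independent samples from $\pi_q$, an accepted point is exactly uniform on $K'$. By (10), the probability that none is accepted is at most $(1-1/21)^{6\ell}\le\zeta^{1/4}$. By Lemma 12, the total error is at most $\varepsilon/2$.

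The algorithm computes $2q+1$ bases. Apply Proposition 5(b) to each call using Lemma 12, and sum using (9). Outside an event of probability $O(qJ\xi)\le\varepsilon/10$, the expected time is at most
$$\mathcal T=\tilde O(\sqrt n\cdot m\tau^{\omega-1}+m\sqrt n\cdot\tau)=\tilde O(m\sqrt n\,\tau^{\omega-1}).$$
Stop the algorithm if its running time exceeds $10\mathcal T/\varepsilon$. This adds at most $\varepsilon/5$ to the error and makes the unconditional expected time $O(\mathcal T)$. ∎

## 6. Volume

For $k<q$, let $Y_k=e^{U_k-U_{k+1}}$ on $K$ and $Y_k=0$ elsewhere. Then $\mathbb E_{\pi_k}Y_k=Z_{k+1}/Z_k$. Together with (10), this gives
$$\operatorname{vol}K'=Z_0\prod_{k=0}^q\mathbb E_{\pi_k}Y_k. \tag{11}$$

**Proof of Theorem 2.** Run the phases of Section 5. Let $N=\lceil Cq/\varepsilon^2\rceil$, for a large constant $C$.

In phase $k$, repeat the first call to Mix $N$ extra times, with the same input and fresh randomness. For $k=0$, use $N$ fresh Gaussian draws instead. Average $Y_k$ over these extra outputs. Substitute the averages, and the value of $Z_0$ from Lemma 11, into (11).

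For the analysis, put
$$\bar Y_k=Y_k/\mathbb E_{\pi_k}Y_k,\qquad Y_k^*=\bar Y_k\mathbf 1\{\bar Y_k\le21\}.$$
We have $\bar Y_q\le21$ by (10), and $\bar Y_k=d\pi_{k+1}/d\pi_k$ for $k<q$. Lemma 10 therefore gives
$$\mathbb E_{\pi_k}Y_k^*=1-O(\zeta),\qquad\pi_k\{\bar Y_k>21\}=O(\zeta).$$
Each extra output has law within $O(\xi)$ of $\pi_k$. So, except with probability $O(qN\xi)$, replacing $\bar Y_k$ by $Y_k^*$ changes none of the averages.

Let $\mathcal F$ be the whole history of the two groups. Given $\mathcal F$, all extra outputs are independent. Let $e_k$ be the conditional mean of $Y_k^*$ at an extra output of phase $k$. For $k\ge1$, it is a function of $u$ and the input point.

For each adapted $u$, apply Proposition 5(a) to the dominated input measure of Lemma 12, restricted first to $\{e_k>1\}$ and then to $\{e_k\le1\}$. This gives $\mathbb E|e_k-1|=O(\xi)$. For $k=0$, the same bound follows from Lemma 11. Hence, except with probability $O(q\sqrt\xi)$,
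$$|e_k-1|\le\sqrt\xi\quad\text{for all }k.$$

Condition on such a history. The averages of the $Y_k^*$ are independent, with means $e_k$ and variances $O(1/N)$. Their product has mean $1\pm O(q\sqrt\xi)$ and variance $O(q/N)$. Our choice of $\zeta$ makes both $q\sqrt\xi$ and $qN\xi$ much smaller than $\varepsilon$. By Chebyshev's inequality, the estimate is within $1\pm\varepsilon$ of $\operatorname{vol}K$ with probability at least $0.9$.

By (9), outside an event of probability at most $0.01$, the expected time is
$$\tilde O(m\sqrt n\,\tau^{\omega-1}+Nm\sqrt n\,\tau)=\tilde O(mn\tau/\varepsilon^2).$$
Here we used $\tau^{\omega-2}\le\sqrt n$. Stopping at $100$ times this bound leaves success probability above $3/4$. ∎

## 7. Subcubic time

The extra calls within a phase share one matrix $W$, so their row operations can be batched. We use the fact that an $m\times m$ matrix can be multiplied by an $m\times\lceil\sqrt m\rceil$ matrix in time $O(m^{2.05})$ [LG].

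**Proof of Theorem 3.** Take $\tau=n$ and $N=\lceil C(q+\sqrt m)/\varepsilon^2\rceil$. The phases of Section 5 cost $\tilde O(m^{\omega+1/2})$ in total. So does computing $G=WW^\top$ in every phase. The Gaussian draws for $k=0$ cost $\tilde O(m^{2.5}/\varepsilon^2)$.

Fix a phase $k\ge1$, and write $\mathcal C=\mathcal C(\alpha_k)$.

*Batching.* The state of a run is $p=W^\top c$, where $c_i$ is the sum of the polynomials pushed at row $i$. A Read needs one entry of $Gc$.

Let each run store $Gc$ as of its last refresh, together with the list of pushes made since. Execute $\lceil\sqrt m\rceil$ runs together, in rounds of $b=\lceil m^{0.85}\rceil$ row operations per run. A row operation then costs $O(b)$. At the end of each round, refresh $Gc$ for all the runs in time $O(m^{2.05})$. A reset costs $O(m)$, which we charge to the $m$ pushes that follow it.

*Long runs.* Proposition 5 bounds only the expected length of a run, and one long run could hold up its batch. Call a run *long* if it needs more than $m^{0.15}\mathcal C$ row operations, and *short* otherwise. We estimate the two contributions separately and add them.

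- Average $Y_k\mathbf 1_{\rm short}$ over $N$ batched runs, stopping each as soon as it becomes long.
- Average $Y_k\mathbf 1_{\rm long}$ over $N'=\lceil Nm^{-0.15}\rceil$ further independent runs, completed without batching.

Analyze this estimator as in Section 6, with $Y_k^*$ in place of $Y_k$. Given $\mathcal F$, its mean is still $e_k$. Its variance is $O(1/N+\gamma_k/N')$, where $\gamma_k=\Pr(\text{long}\mid\mathcal F)$.

Markov's inequality gives $\mathbb E\gamma_k\le m^{-0.15}+O(\xi)$. So with probability at least $0.99$, the conditional variances sum to $O(q/N)$. The accuracy argument of Section 6 then applies unchanged.

*Cost.* We again exclude the negligible events of Proposition 5(b) and Lemma 12. A batch has $O(\mathcal Cm^{-0.7})$ rounds, so its refreshes cost $O(\mathcal Cm^{1.35})$. Its row operations cost $O(\sqrt m\,\mathcal Cb)=O(\mathcal Cm^{1.35})$ in expectation. There are $\tilde O(\varepsilon^{-2})$ batches. The unbatched runs cost $\tilde O(N'\mathcal Cm)=\tilde O(\mathcal Cm^{1.35}/\varepsilon^2)$ in expectation.

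By (9), these costs sum over the phases to $\tilde O(m^{2.85}/\varepsilon^2)$. Imposing a time limit as in Section 6 completes the proof. ∎

**Scope.** The bounds count real arithmetic operations, as in [GSTY]. We do not analyze bit complexity or claim a matching lower bound. For bounded treewidth and $m=O(n)$, we obtain $\tilde O(n^{3/2})$ time for sampling and $\tilde O(n^2/\varepsilon^2)$ for volume. Whether such polytopes can be sampled in nearly linear time remains open.

## References

- [BL] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*, 1976.
- [BS] N. Bou-Rabee, J. M. Sanz-Serna. Randomized Hamiltonian Monte Carlo. *Ann. Appl. Probab.*, 2017.
- [CFM] D. Cordero-Erausquin, M. Fradelizi, B. Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. *J. Funct. Anal.*, 2004.
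- [CK] Y. Chen, Y. Kook. On two proofs of $d^2$ mixing of weighted Dikin walks. arXiv:2608.28566.
- [CLS] M. Cohen, Y. T. Lee, Z. Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
- [DFK] M. Dyer, A. Frieze, R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM*, 1991.
- [DLY] S. Dong, Y. T. Lee, G. Ye. A nearly-linear time algorithm for linear programs with small treewidth: a multiscale representation of robust central path. arXiv:2011.05365.
- [DMS] J. Dolbeault, C. Mouhot, C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. *Trans. AMS*, 2015.
- [EL] A. Eberle, F. Lörler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. arXiv:2412.16710.
- [FHLG] D. Foreman-Mackey, D. Hogg, D. Lang, J. Goodman. emcee: the MCMC hammer. *PASP*, 2013.
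- [FMW] M. Fradelizi, M. Madiman, L. Wang. Optimal concentration of information content for log-concave densities. *High Dimensional Probability VII*, 2016.
- [GKV] K. Gatmiry, J. Kelner, S. Vempala. Sampling with barriers: faster mixing via Lewis weights. arXiv:2303.00480.
- [GSTY] A. Gu, B. Shi, K. Tian, H. Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
- [JLLV] H. Jia, A. Laddha, Y. T. Lee, S. Vempala. Reducing isotropy and volume to KLS: faster rounding and volume algorithms. arXiv:2008.02146.
- [K] Y. Kook. Beyond the $d^{2.5}$-mixing bound for Dikin walks on polytopes. arXiv:2607.13943.
- [LG] F. Le Gall. Faster algorithms for rectangular matrix multiplication. FOCS 2012.
- [LoV1] L. Lovász, S. Vempala. Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm. *JCSS*, 2006.
- [LoV2] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms*, 2007.
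- [LPST] Y. P. Liu, R. Peng, A. Stepin, C. Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
- [LS] Y. T. Lee, A. Sidford. Solving linear programs with $\sqrt{\mathrm{rank}}$ linear system solves. arXiv:1910.08033.
- [LV] Y. T. Lee, S. Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. STOC 2018.
- [M] E. Milman. On the role of convexity in isoperimetry, spectral gap and concentration. *Invent. Math.*, 2009.
- [MV] O. Mangoubi, N. Vishnoi. Faster polytope rounding, sampling, and volume computation via a sub-linear ball walk. FOCS 2019.
- [PP] A. Pakman, L. Paninski. Exact Hamiltonian Monte Carlo for truncated multivariate Gaussians. *J. Comput. Graph. Statist.*, 2014.
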